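# Grafting along laminations with ideal arcs, and the Kojima–Mizushima–Tan conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Scannell–Wolf grafting theorem to measured laminations with leaves ending at marked points. With no marked points the statement is their homeomorphism theorem. When the leaves form a cell decomposition, it proves the Kojima–Mizushima–Tan conjecture on circle packings in every genus g ≥ 2, together with its extension to Delaunay circle patterns.

## 1. Introduction

Let S be a closed oriented surface of genus g ≥ 2, and put Γ = π₁S. Write 𝒯(S) for Teichmüller space and 𝒫(S) for the space of marked complex projective structures.

### Previous results

Scannell and Wolf [SW], building on Tanigawa [T] and McMullen [M], proved that conformal grafting gr_λ : 𝒯(S) → 𝒯(S) is a homeomorphism, indeed a real-analytic diffeomorphism, for every measured lamination λ. They allow punctures, but only laminations that stay away from them. Dumas and Wolf [DW] proved the companion theorem in which the surface is fixed and λ varies.

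For laminations that run into punctures, the corresponding problem contains a conjecture of Kojima, Mizushima and Tan [KMT1, KMT2]: the space of projective surfaces with a circle packing of given nerve projects homeomorphically to 𝒯(S). The version for Delaunay circle patterns is posed in [SY] and is Conjecture A of [L2], where the analogy with [SW] is explained. The best previous results that I know are these.

- For packings by one circle, the space is a cell and the projection is proper [KMT1, KMT2].
- The projection is always proper (Schlenker–Yarmola [SY]).
- For packings, the space is a manifold of dimension 6g−6 immersed in 𝒫(S) (Bonsante–Wolf [BW]).
- The torus was treated by Lam [L1].

For g ≥ 2, local injectivity and connectedness remained open. For general intersection angles, so did smoothness.

### Statement

Let V ⊂ S be a finite set, possibly empty, and put Σ = S∖V. Let 𝒯(Σ) be the Teichmüller space of complete finite-area hyperbolic metrics on Σ. Consider a measured lamination

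$$\lambda=\theta+\nu .$$

Here θ assigns positive weights to a family G of disjoint, essential, pairwise non-isotopic ideal arcs, and ν is any compactly supported measured lamination disjoint from G. We view G as a graph in S with vertex set V. Tildes denote lifts to the universal cover of S. Call λ **admissible** if:

- **(A1)** The weights at each vertex sum to 2π.
- **(A2)** Every simple closed curve in $\tilde S\setminus\tilde V$ enclosing at least two vertices crosses edges of total weight greater than 2π.
- **(A3)** The fundamental group of each component of G has non-cyclic image in Γ.

Fix X ∈ 𝒯(Σ) and p ∈ V. Let θ₁,…,θ_k be the weights at p in clockwise order. On the horocycle of length 1 about p, let l_j be the length between the j-th and (j+1)-st edge. After grafting along λ, the holonomy about p is conjugate to translation by

$$b_p(X)=\sum_j l_j\,e^{i(\theta_1+\dots+\theta_j)} .$$

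When this vanishes, a neighbourhood of the cusp becomes a punctured neighbourhood of ∞ in the Riemann sphere, and the projective structure extends over p. So on the **balanced locus**

$$B_\theta=\{X\in\mathcal T(\Sigma): b_p(X)=0\text{ for all }p\in V\}$$

we obtain a map Gr_λ : B_θ → 𝒫(S), and its projection gr_λ : B_θ → 𝒯(S).

**Theorem 1.** *For every admissible λ = θ+ν, the set B_θ is a real-analytic submanifold of 𝒯(Σ) of dimension 6g−6, and*

$$\mathrm{gr}_\lambda:B_\theta\to\mathcal T(S)$$

*is a real-analytic homeomorphism. If ν is a weighted multicurve, possibly empty, it is a diffeomorphism.*

For V = ∅ the hypotheses are vacuous and B_θ = 𝒯(S), so we recover the Scannell–Wolf homeomorphism theorem. We do not use that theorem in the proof. The opposite extreme, where G cuts S into discs, gives the following.

**Corollary 2.**

1. *Let G be a cell decomposition of S with weights θ satisfying (A1) and (A2). The space of marked projective surfaces with a Delaunay circle pattern of combinatorics G and exterior intersection angles θ projects diffeomorphically to 𝒯(S).*
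2. *(The Kojima–Mizushima–Tan conjecture.) Let τ be a triangulation of S whose lift to $\tilde S$ is a simple graph. The space of marked projective surfaces with a circle packing of nerve τ projects homeomorphically to 𝒯(S).*

Condition (A3) cannot be dropped. If a component of G fills an essential annulus, pushing it around that annulus is a mapping class of Σ of infinite order. It fixes λ and is trivial on S, so every nonempty fibre of gr_λ is infinite.

### Method

A deformation that fixes the conformal structure splits into a change of Schwarzian derivative and a motion of the vertices. If it also fixes λ, a certain Hermitian form takes the same value on the two parts. We show that the form is negative on the first part and positive on the second.

Negativity is an integration by parts in the spirit of [SW]. Positivity is the main new step, and is proved by deleting vertices in a tower of finite covers. The form comes from the symplectic pairing studied in this setting by Lam [L2]. The term lost at each deletion is a case of the Kähler form of David and Eynard [DE] for planar Delaunay triangulations; a related sign argument appears in Choi [C]. The last step, from multicurves to general ν, uses an idea of Dular and Schlenker [DS].

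## 2. Preliminaries

When ν is a multicurve, the grafted surface minus V is divided into **plaques** and **strips**. A plaque is a hyperbolic surface with geodesic boundary, whose ideal corners are vertices. Each lifted plaque lies in a round disc whose hyperbolic metric it carries; we call this its disc.

A strip has a coordinate ζ = x+iy, with y running from 0 to the weight, such that e^ζ is a projective chart. It is either a **lune**, with x ∈ ℝ and both ends at vertices, or a cylinder. The disc of the leaf y = y₀ is {|y−y₀| < π/2}.

We use the following known results. See [D] for an account of (F1)–(F3).

**(F1)** (Thurston; see [KT].) Grafting is a homeomorphism ℳℒ(S)×𝒯(S) → 𝒫(S). We write its inverse as Z ↦ (μ(Z), X(Z)). Developing maps of grafted surfaces depend continuously on the metric and the lamination. Together with the explicit model near V, this shows that Gr_{θ+ν}X is continuous in (θ,ν,X), with zero weights allowed.

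**(F2)** ([KP], [T].) A grafted surface carries the Thurston metric, which is hyperbolic on plaques and equals |dζ| on strips. At each point it is the smallest of the hyperbolic metrics of the round discs containing that point. The collapsing map to the original hyperbolic surface is 1-Lipschitz, and transverse measure is at most length. Every round disc lies in a maximal one. For a multicurve, the maximal discs are the discs of plaques and leaves.

For a closed surface Z over Y ∈ 𝒯(S), the Thurston metric dominates the hyperbolic metric of Y. Its area is A(Z) = 2π|χ(S)| + ℓ_{X(Z)}(μ(Z)). Using it as a test metric for extremal length gives

$$\ell_{X(Z)}(\alpha)^2\le A(Z)\,\mathrm{Ext}_Y(\alpha),\qquad A(Z)\le \mathrm{Ext}_Y(\mu(Z))+4\pi|\chi(S)| .\tag{1}$$

The first inequality holds for all α ∈ ℳℒ(S), and the second follows by taking α = μ(Z).

**(F3)** (Hejhal, Earle, Hubbard; see [H].) Holonomy is a local biholomorphism from 𝒫(S) to the character variety. Let 𝔤 be the space of Möbius vector fields. The derivative of 𝒫(S) → 𝒯(S) is the map H¹(Γ,𝔤) → H¹(Y,TY) induced by including 𝔤 in the holomorphic vector fields on $\tilde Y$.

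**(F4)** (Bobenko–Springborn [BS, Theorem 4].) Let G be a cell decomposition of S with weights in (0,π) satisfying (A1). Suppose that every disc obtained by cutting along dual edges has boundary weight at least 2π, with equality only for a single dual face. Then there is a unique hyperbolic surface with a circle pattern of these combinatorics and angles.

Conditions (A1) and (A2) imply the hypotheses on the weights in (F4). The condition on discs is immediate. To see that θ_e < π, note first that $\tilde G$ has no loop. A loop would enclose a vertex, and a curve just inside it would have weight both at least 2π and less than 2π. Now (A2), applied to a curve around a lift of e, gives 4π−2θ_e > 2π.

When G is a cell decomposition, the discs of the plaques of Gr_θX form a Delaunay circle pattern. Conversely, the ideal polygons inscribed in the discs of a pattern glue to a balanced surface. This standard correspondence identifies B_θ with the space in Corollary 2(1); see [SY, §3] and [L2, §1.1]. So in this case (F4) says that **exactly one X ∈ B_θ has μ(Gr_θX) = 0**.

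### Links

A **decomposition** of a closed projective surface Z is any division of the complement of a finite set V into plaques and strips as above. Its graph G has one edge for each lune. All our decompositions will satisfy (A3). This condition passes to finite covers, because a torsion-free virtually cyclic group is cyclic.

**Lemma 3.** *Normalize the developing map so that a vertex p ∈ $\tilde V$ is at ∞. Then its neighbours z₁,…,z_k are the corners of a strictly convex polygon K_p with exterior angles θ₁,…,θ_k. In particular k ≥ 3, and $\tilde G$ is a simple graph.*

*Proof.* The lunes at p are sectors with apexes z_j and angles θ_j, which sum to 2π. The plaque between two consecutive lunes has as its disc a half-plane bounded by the line z_jz_{j+1}. Its two sides at p are rays perpendicular to that line. Hence z₁…z_k is a closed polygon that turns by θ_j at z_j. It is strictly convex if all θ_j < π.

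Otherwise the directions of its sides lie in a closed half-circle, which forces k = 2 and θ₁ = θ₂ = π. The same then holds at the neighbours of p. So the component of G is a cycle, contrary to (A3). ∎

## 3. A Hermitian form

Fix a decomposition of Z. Give 𝔤 the invariant complex bilinear form for which (az²+bz+c)∂_z has square b²−4ac. For N = ½(z−z₀)²∂_z we have

$$\langle m,N\rangle=-m(z_0).\tag{2}$$

Let 𝔫_p be the line of fields with a double zero at p. By (2), it is orthogonal to every field vanishing at p.

On each plaque, reflection in the boundary of its disc defines an antilinear involution $m\mapsto\bar m$ of 𝔤, which conjugates the bilinear form. It fixes the field ∂_ζ of every adjacent strip. Note that ⟨∂_ζ,∂_ζ⟩ = 1.

A **deformation** is a continuous, piecewise smooth map $s:\tilde S\setminus\tilde V\to\mathfrak g$ with the following properties.

- **(D1)** s(γz) = γ_*s(z) + u_γ for a cocycle u : Γ → 𝔤.
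- **(D2)** Near each vertex p, s takes values in c_p + 𝔫_p for some c_p ∈ 𝔤.
- **(D3)** On each lifted strip, s = m + f(x)∂_ζ with m ∈ 𝔤 constant.

The **velocity** at p is the tangent vector ξ_p = c_p(p). By (D2), f is constant near each end of a lune.

Define $\overline{ds}$ by reflection on plaques, and as $\overline{f'}\,dx\,\partial_\zeta$ on strips. The definitions agree along common boundaries. So $\overline{ds}$, like ds, is a closed form on Σ with values in the flat bundle with fibre 𝔤, and it is 𝔫_p-valued near p. Call s **real** if $\overline{ds}=ds$. Put

$$h(s)=\operatorname{Im}\int_\Sigma\langle ds\wedge\overline{ds}\rangle .$$

The integrand vanishes on strips and near vertices.

**Lemma 4.** *Any cocycle u and any fields c_p with c_{γp} = γ_\*c_p + u_γ come from a deformation. We may also arrange that:*

- *on each lune, f runs along a line segment in ℂ;*
- *near each plaque corner, s is constant along the geodesics ending there;*
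- *(D3) holds along any given finite family of disjoint diagonals of plaques, viewed as lunes of angle 0.*

*Proof.* On a lune from p to q, choose m with m(p) = c_p(p) and m(q) = c_q(q). Choose f(±∞) so that m+f∂_ζ has the 1-jets of c_p and c_q at the respective ends, and interpolate along a segment. On a cylinder with generator γ, the map 1−γ_* is invertible on 𝔤/ℂ∂_ζ, because the holonomy is hyperbolic. So (D1) and (D3) can be solved there. Interpolate across the corners inside c_p+𝔫_p, and extend over the plaques by a partition of unity. ∎

**Lemma 5.** *If s₁+s₂ is real and s₂ has zero cocycle, then h(s₁) = h(s₂).*

*Proof.* Put A = ds₁ and B = ds₂, and write (α,β) = ∫⟨α∧β⟩. This pairing is skew. By Stokes' theorem,

$$(B,A)=\sum_p\Big\langle c_p(s_2),\oint_pA\Big\rangle=0,$$

since A is exact around p. Here and below, ∮_p is taken clockwise around p.

From $\bar A+\bar B=A+B$ we get $(A,\bar A)=-(A,\bar B)$ and $(B,\bar B)=-(B,\bar A)$. Since $(B,\bar A)=-\overline{(A,\bar B)}$, these two numbers have the same imaginary part. ∎

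## 4. The form is negative on changes of Schwarzian

Let Y be the Riemann surface underlying Z. Let v be a holomorphic vector field on $\tilde Y$ with v−γ_*v = u_γ ∈ 𝔤 for all γ ∈ Γ. Let J(z) ∈ 𝔤 be the Möbius field with the same 2-jet as v at z. Then J satisfies (D1). Let s_v be a deformation given by Lemma 4 for the cocycle u and the fields c_p = J(p).

**Proposition 6.** *We have h(s_v) ≤ 0, with equality only if v ∈ 𝔤.*

*Proof.* In a projective chart, dJ = v‴N dz, where N is the field in (2) based at the current point. If the disc of a plaque is the upper half-plane, then $\langle N,\bar N\rangle=2(\operatorname{Im}z)^2$. Therefore

$$E:=\operatorname{Im}\int_{\rm plaques}\langle dJ\wedge d\bar J\rangle=-4\int_{\rm plaques}|v'''|^2(\operatorname{Im}z)^2\,d\,\mathrm{Area}_z\le0 ,$$

with equality only if v ∈ 𝔤. We show that h(s_v) ≤ E.

Put s = s_v and σ = J−s. This is a section of the flat bundle, and on plaques

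$$\operatorname{Im}\langle dJ\wedge d\bar J\rangle-\operatorname{Im}\langle ds\wedge d\bar s\rangle=d\operatorname{Im}\langle\sigma,d\bar J+d\bar s\rangle .$$

Apply Stokes' theorem. A small arc across a corner p contributes nothing in the limit. Indeed, on it σ is bounded and ∫|dJ| → 0. Also $\langle\sigma,d\bar s\rangle=\langle J-c_p,d\bar s\rangle$, where J → c_p and ∫|ds| is bounded. Hence

$$E-h(s)=\sum_{\rm strips}\big(\beta(\text{weight})-\beta(0)\big),\qquad \beta(y)=\operatorname{Im}\int\langle\sigma,\overline{\partial_xJ}+\overline{\partial_xs}\rangle\,dx .$$

The integral defining β(y) is over the leaf at height y, and the bar is reflection in the boundary of that leaf's disc. It suffices to show β′ ≥ 0.

Write s = m+f∂_ζ and v−m = w(ζ)∂_ζ. At a point ζ₀ put N = (cosh(ζ−ζ₀)−1)∂_ζ. Then, with w and its derivatives evaluated at ζ₀,

$$J-m=\big(w+w'\sinh(\zeta-\zeta_0)\big)\partial_\zeta+w''N,\qquad \partial_xJ=(w'''-w')N .$$

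The reflection fixes ∂_ζ and changes the sign of cosh(ζ−ζ₀)∂_ζ, so $\bar N=-N-2\partial_\zeta$. Moreover ⟨σ,N⟩ = −(w−f) and ⟨σ,∂_ζ⟩ = w−f−w″. So the integrand of β is

$$(2w''-(w-f))\,\overline{(w'''-w')}+(w-f-w'')\,\overline{f'} .$$

On a cylinder, w−f, f′ and w′ are periodic. On a lune, they and their derivatives decay exponentially, because c_p = J(p). So we may integrate by parts in x, and obtain

$$\beta(y)=\operatorname{Im}\int\Big(2w''\,\overline{w'''}+3w'\,\overline{w''}+(w-f)\,\overline{(w'+f')}\Big)dx .$$

Since ∂_y w = iw′ and ∂_y f = 0, one more integration by parts gives

$$\beta'(y)=\int\big(4|w'''|^2+6|w''|^2+2|w'|^2\big)\,dx\ge0 .\qquad∎$$

## 5. The form is positive on motions of the vertices

In this section all deformations have zero cocycle. Their velocities then form an element ξ of ⊕_{p∈V} T_pZ. By Lemma 4, every ξ occurs.

**Lemma 7.** *The number h(s) depends only on ξ. It is a sum over p ∈ V of terms, each determined by the positions and velocities of a lift of p and its neighbours.*

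*Proof.* By Stokes' theorem, $h(s)=\sum_p\operatorname{Im}\langle c_p,\oint_p\overline{ds}\rangle$. Put p at ∞. Near p on the j-th lune we have s = c_p+t_j∂_z. Evaluating this field at z_j and using (D3) gives t_j = ξ_{z_j}−c_p(z_j). Reflecting in the sides of K_p, we find

$$\oint_p\overline{ds}=\sum_j (z_{j+1}-z_j)\,\overline{\left(\frac{t_{j+1}-t_j}{z_{j+1}-z_j}\right)}\;\partial_z .$$

Changing c_p while fixing ξ_p changes t_j by an affine function of z_j. This leaves the sum unchanged, because the polygon closes. Finally, ⟨c_p,∂_z⟩ depends only on ξ_p. ∎

We write h_V(ξ) for this number. It is 0 if V is empty. Passing to a cover of degree d multiplies it by d.

Call I ⊂ V **independent** if no edge has both ends in I. In particular, there are no loops at I.

**Lemma 8 (deleting vertices).** *If I is independent, then Z has a decomposition with vertex set V∖I, satisfying (A3), such that*

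$$h_V(\xi)=h_{V\setminus I}(\xi)+\sum_{p\in I}Q_p(\xi).$$

*Here Q_p(ξ) ≥ 0, with equality exactly when ξ agrees with a single Möbius field at a lift of p and all its neighbours. The construction commutes with finite covers.*

*Proof.* **The new decomposition.** At each plaque corner belonging to I, cut off the ideal triangle spanned by that corner and the two adjacent corners. These *ears* have disjoint interiors, since I is independent. The *star* of p ∈ I consists of p, its lunes and its ears. With p at ∞, the star develops injectively onto the region outside K_p and outside the outer half-discs on the sides of K_p.

Consider the ideal polyhedra in ℍ³ with vertex sets {z₁,…,z_k,∞} and {z₁,…,z_k}. Regard the second as two-sided if it is flat. Nearest-point retraction onto either polyhedron divides the sphere into plaques and lunes. The plaques and leaves whose discs are bounded in ℂ are the same for both. So the remaining pieces cover the same region.

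For the first polyhedron, this region is the star. For the second, the remaining pieces are:

- polygons whose discs are exteriors of circles, corresponding to a subdivision of K_p by diagonals;
- a lune for each of those diagonals;
- a lune of positive angle along each side of K_p.

Replace each star by these pieces, and merge adjacent lunes. This gives a decomposition with vertex set V∖I. Every edge path through p can be rerouted along ∂K_p, so (A3) persists.

**The contribution of a triangle.** Triangulate the new polygons by diagonals. Using the construction in Lemma 4, choose deformations for the old and new decompositions that agree outside the stars.

Take a triangle with corners p₁,p₂,p₃ in positive order. Let m be the Möbius field that agrees with ξ at these corners. Let a_i be the derivative of c_{p_i}−m at its zero p_i. On the side from p_i to p_j we have s−m = f∂_ζ, with f running along a segment from a_i to −a_j. By Stokes' theorem, the triangle contributes

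$$\operatorname{Im}\oint\langle s-m,d\bar s\rangle=\operatorname{Im}(\bar a_1a_2+\bar a_2a_3+\bar a_3a_1)\tag{3}$$

to h. This is twice the signed area of the Euclidean triangle a₁a₂a₃. Define Q_p as the sum of (3) over the ears at p, minus its sum over the new triangles. Thus Q_p is a sum over an oriented triangulated sphere.

This sum does not depend on the derivatives of the fields c at the vertices of the sphere. Indeed, a_i+a_j is the same in the two triangles along an edge ij, since their fields m differ by a multiple of ∂_ζ. Changing the derivative at vertex i by ε changes the term of a triangle ijk by

$$\operatorname{Im}\big(\bar\varepsilon\,[(a_i+a_j)-(a_i+a_k)]\big),$$

and these changes telescope around i.

So put p at ∞ and subtract a Möbius field to make ξ_p = 0. We may take each c_{z_j} to be a constant field. For an ear, m is affine. Two of the a_i then coincide, and (3) vanishes.

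For a new triangle T, let κ_T be the leading coefficient of m. Then a_i = −2κ_T z_i + const. The disc of T is the exterior of a circle, so its positive order is clockwise in the plane. Hence

$$Q_p(\xi)=8\sum_T|\kappa_T|^2\operatorname{Area}(T),$$

where Area(T) is the area of the corresponding Euclidean triangle in K_p. This vanishes exactly when ξ_{z_j} is an affine function of z_j. ∎

**Proposition 9.** *We have h_V(ξ) > 0 for every ξ ≠ 0.*

*Proof.* **Nonnegativity.** Consider a decomposition of a degree d cover of Z, with n vertices and density δ = n/d. Complementary discs of its graph have at least three sides. By Euler's formula there are therefore at most 3n+3d|χ(S)| edges, so the average valence is at most 6+6|χ(S)|/δ.

By Lemma 3 and residual finiteness of Γ, the graph has no loops in some further finite cover. A loopless graph of average valence D has an independent set containing at least a fraction 1/(D+1) of its vertices (Turán's theorem). Deleting such a set gives a decomposition of density at most

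$$\delta\Big(1-\frac1{7+6|\chi(S)|/\delta}\Big).$$

Iterating, we obtain covers of degrees d_j with vertex sets V_j such that |V_j|/d_j → 0.

On the j-th cover, let $\hat V$ be the full preimage of V. Lifting all the earlier deletions to this cover gives a sequence of deletions from $\hat V$ to V_j. Let ξ′ equal the lift of ξ on $\hat V\setminus V_j$, and 0 on V_j. By Lemma 8,

$$h_{\hat V}(\xi')\ge h_{V_j}(0)=0 .$$

By Lemma 7, $|h_{\hat V}(\xi')-d_jh_V(\xi)|\le C|V_j|$, where C depends only on ξ and the original decomposition. Dividing by d_j and letting j → ∞ gives h_V(ξ) ≥ 0.

**Strictness.** Suppose h_V(ξ) = 0. Pass to a finite cover in which G is a simple graph, and delete any one vertex q. Nonnegativity and Lemma 8 give Q_q(ξ) = 0 and h_{V∖q}(ξ) = 0. So at every q ∈ $\tilde V$ there is a unique Möbius field m_q that agrees with ξ at q and its neighbours.

Let p be a neighbour of q. Since h_{V∖q}(ξ) = 0, the same conclusion holds at p after q is deleted. The new neighbours of p include at least two old ones, so the field obtained is still m_p. They also include a corner r of K_q adjacent to p. Thus m_p and m_q agree at the three distinct points p, q, r, and so m_p = m_q.

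Hence ξ is given on each component of $\tilde G$ by one Möbius field m, invariant under the stabilizer of the component. Build a compact surface S₀ from the corresponding component of G. Take its vertices and lunes, the adjacent polygonal plaques, and the adjacent crowns, that is, the annuli cut off from the other adjacent plaques by closed geodesics. By (A3), χ(S₀) < 0.

The field m descends to a holomorphic vector field on S₀. Along each boundary geodesic it is invariant under the hyperbolic holonomy, so it is a constant complex multiple of the unit tangent. If m ≠ 0, the Poincaré–Hopf theorem says that m has χ(S₀) zeros counted with multiplicity. This is impossible, so m = 0 and ξ = 0. ∎

## 6. Infinitesimal rigidity

**Proposition 10.** *Let λ be admissible, with ν a multicurve. Then b = (b_p) : 𝒯(Σ) → ℂ^V is a submersion along B_θ, and gr_λ is a local diffeomorphism on B_θ.*

*Proof.* Fix X ∈ B_θ and put Z = Gr_λX. Let W be the kernel of db at X. Then dim W ≥ 6g−6.

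Represent Ẋ ∈ W by a path X_t in which the leaves of λ are fixed curves in Σ. This gives flat PSL₂(ℝ)-connections ∇_t on a fixed bundle. Their adjoint bundles have parallel sections: the unit translation along each leaf, and the parabolic generator near each cusp. After a t-dependent gauge transformation, these sections are independent of t. The derivative α of ∇_t at t = 0 is then a closed real form that commutes with them. So α is 𝔫_p-valued near p, and its restriction to each leaf is a multiple of the unit translation.

The flat connection of the grafted surface is obtained by complexifying ∇_t, pulling back by the collapsing map, and adding the bending term ±i∂_ζ dy on strips. That term is independent of t. So the derivative of the grafted connection is the pullback of α. Its period around p is the derivative of the peripheral holonomy, which vanishes because db_p(Ẋ) = 0. It therefore has a primitive s on $\tilde S\setminus\tilde V$.

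This s is a real deformation. Up to sign, its cocycle u is the derivative of the holonomy. Taking the image of u as in (F3) defines a linear map

$$L:W\to H^1(Y,TY).$$

Suppose LẊ = 0. Then u_γ = v−γ_*v for a holomorphic vector field v on $\tilde Y$. The deformation s−s_v has zero cocycle; call its velocity ξ. Lemma 5 and Propositions 6 and 9 give

$$0\ge h(s_v)=h_V(\xi)\ge0 .$$

So v ∈ 𝔤 and ξ = 0.

Thus s−v has zero cocycle and zero velocities. On each strip it is a multiple of ∂_ζ. For a lune this is because it vanishes at both ends, and for a cylinder it follows from equivariance. So s−v descends to a section of the complexified flat bundle of X, with derivative α. Hence α is exact, and Ẋ = 0.

So L is injective. It follows that dim W = 6g−6 and that b is a submersion at X. By (F3), L is, up to sign, the derivative of gr_λ. ∎

## 7. Properness

**Lemma 11.** *Let Z = Gr_{θ+ν}X with X balanced and all θ_e < π. If a closed curve γ in Σ crosses G exactly N times, then*

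$$i_S(\gamma,\mu(Z))\le\pi(N+1)+i_\Sigma(\gamma,\nu).$$

*Proof.* We first prove a claim about any Z ∈ 𝒫(S): if z and γz are joined in $\tilde Z$ by a chain of M successively overlapping round discs, then i(γ,μ(Z)) ≤ πM.

The hypothesis is open in Z, as one sees by shrinking the discs slightly. So by (F1) we may assume that μ(Z) is a multicurve. The maximal discs are then the points of the dual tree. Each z determines a point of the tree, namely its plaque or leaf.

Let z lie in a maximal disc D. Move along the tree from D towards the point determined by z. The height of z above the next leaf, in that leaf's strip coordinate, starts below π/2. It decreases at unit speed as we cross a strip. It does not increase as we cross a plaque, since it is an increasing function of the distance from z to the leaf in the plaque's disc. So we travel less than π/2. Hence every round disc has image of diameter at most π in the tree, and the claim follows.

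If ν = 0, then γ passes through N+1 plaques. Consecutive discs overlap because θ_e < π, so the claim applies.

Now let ν be a multicurve, and put Z₀ = Gr_θX. Each component c of ν is a closed geodesic in a plaque. The disc of that plaque is invariant under the deck transformation c. A larger round disc would contain a fixed point of the holonomy of c, and hence an accumulation point of an orbit. So the disc is maximal in $\tilde Z_0$, and both fixed points are ideal boundary points of $\tilde Z_0$.

Therefore c is a closed geodesic in a plaque, or a closed leaf, of the Thurston decomposition of the closed surface Z₀. Inserting cylinders along these curves gives μ(Z) = μ(Z₀)+ν, and the inequality follows. The case of general ν follows by continuity. ∎

**Proposition 12.** *Let θ+ν be admissible. Let θ_k → θ be nonnegative weights satisfying (A1) on a fixed finite arc system that contains G and is disjoint from ν. Suppose X_k ∈ B_{θ_k} and that gr_{θ_k+ν}X_k is bounded in 𝒯(S). Then X_k has a convergent subsequence.*

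*Proof.* Put Z_k = Gr_{θ_k+ν}X_k. By Lemma 11, μ(Z_k) is bounded. By (1), so are A(Z_k) and X(Z_k). After passing to a subsequence and applying isotopies of S, the projective atlases of Z_k converge smoothly and the positions of the vertices converge.

**Vertices do not collide.** The θ-weights of curves form a discrete set. So the weights in (A2) are at least 2π+2η for some η > 0. For large k, the corresponding θ_k-weights are at least 2π+η.

A colliding cluster of vertices would be surrounded by round annuli in Z_k∖V with moduli tending to infinity. Seen from a point of the core circle, such annuli contain round discs converging to a half-plane with the centre on its boundary. By (F2), the core circles then have length at most 2π+o(1) in the Thurston metric of Z_k∖V. But this length bounds their θ_k-weight, a contradiction.

Hence there are diffeomorphisms ψ_k of S, fixing V pointwise and isotopic to the identity on S, such that the atlases ψ_kZ_k converge. By (F2), the Thurston metrics of ψ_kZ_k∖V are uniformly bounded on compact subsets of Σ. So every closed curve in Σ has bounded length on ψ_kX_k and bounded intersection number with ψ_kθ_k.

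The first bound shows that ψ_kX_k is bounded in 𝒯(Σ). Apply the second to a filling family of curves. Since the weights on G are bounded below, each edge of G has only finitely many images under the ψ_k, up to isotopy. Passing to a subsequence, we may assume that each ψ = ψ₁⁻¹ψ_k fixes G pointwise after an isotopy of Σ.

**Such a ψ is trivial on Σ.** Take the lift $\tilde\psi$ that commutes with Γ. On each component of $\tilde G$ it agrees with a deck transformation. That transformation commutes with the stabilizer of the component, which is non-cyclic by (A3). So it is the identity, and $\tilde\psi$ fixes $\tilde G$ pointwise.

All components of $\tilde G$ are unbounded, so its complementary regions are simply connected. Hence ψ fixes, up to isotopy, every ideal arc disjoint from G. It therefore fixes every arc of an ideal triangulation, and is trivial. (If V is empty, ψ is trivial from the start.)

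So the ψ_k all define the same mapping class of Σ, and X_k is bounded. ∎

## 8. Proof of Theorem 1

Suppose first that ν is a multicurve. By Propositions 10 and 12, gr_λ is a proper local diffeomorphism. Since 𝒯(S) is simply connected, each component of B_θ maps diffeomorphically onto it. We must show that B_θ, which does not depend on ν, has exactly one component. This is clear if V is empty.

### Step 1: G is a cell decomposition

By (F4), exactly one point of B_θ has μ = 0. So it suffices to find such a point in every component.

**Claim.** *If Z = Gr_θX has A(Z) ≤ A₀, then its conformal structure Y lies in a compact set depending only on θ and A₀.*

On the lune of an edge e, write the Thurston metric of the closed surface Z as F(ζ)|dζ|. Suppose r = F(ζ₀) ≤ ½. Choose a projective coordinate z in which ζ₀ is at ∞, the disc of its leaf is {|z|>1}, and the leaf is real.

By (F2), the Thurston metric at ζ₀ comes from a round disc D. Comparing densities at ∞ shows that D is the exterior of a circle of radius r. Replacing z by −z if necessary, we may assume that the centre of this circle has real part at most 0. Then the half-leaf (1,∞] lies in D, and has Thurston length at most

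$$\int_1^\infty\frac{2r\,dt}{t^2-r^2}\le\log3<2 .$$

So along any leaf, F > ½ except within length 2 of the ends. The leaf therefore has length at most 4+2∫F²dx. Averaging over y, some leaf of the lune has length at most 4+2A₀/θ_e.

The hyperbolic metric of Y is smaller than the Thurston metric, so G is realized on Y with bounded length. Since G carries Γ, the length of each closed curve on Y is bounded in terms of that curve, θ and A₀. This proves the claim.

Now fix a component of B_θ, and regard it as a section Y ↦ Z(Y) of 𝒫(S) → 𝒯(S). By Lemma 11, μ(Z(Y)) ranges over a bounded set.

Fix Y₀, and let 𝒬 be its space of holomorphic quadratic differentials, with the L¹ norm. The vertical foliation gives a homeomorphism Λ : 𝒬 → ℳℒ(S) that takes rays to rays [HM]. Let Y(q) be the point at distance ‖q‖ on the Teichmüller ray from Y₀ along which the extremal length of Λ(q) decreases. By Teichmüller's theorem, q ↦ Y(q) is a homeomorphism. Define a continuous map 𝒬 → 𝒬 by

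$$\Phi(q)=\Lambda^{-1}\big(\mu(Z(Y(q)))\big).$$

Suppose Φ never vanishes. For each R > 0, apply Brouwer's theorem to RΦ/‖Φ‖ on the ball of radius R. This gives q with ‖q‖ = R such that μ = μ(Z(Y(q))) is a positive multiple of Λ(q). Then

$$\mathrm{Ext}_{Y(q)}(\mu)\le\mathrm{Ext}_{Y_0}(\mu)\le C,$$

with C independent of R. By (1) and the claim, Y(q) lies in a compact set independent of R. This is false for large R. So μ vanishes somewhere on the component, as required.

### Step 2: general G

We deform θ to the weights of a cell decomposition. In each complementary region of G that is not a disc, choose disjoint essential arcs cutting it into discs, and take two parallel copies of each.

An even number 2w of ends then arrives at each boundary circle of the region. Slide these ends onto one edge e of that circle. Then slide the first w to one end of e, and the last w to the other end. Give each new arc weight t, and lower the weight of e by wt. Do this for every boundary circle, and merge parallel arcs.

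The resulting weights θ_t satisfy (A1), and θ₀ = θ. For small t they satisfy (A2), by the margin η in the proof of Proposition 12. For small t > 0 their support is a cell decomposition. So for small ε, Propositions 10 and 12 and the implicit function theorem show that

$$\{(t,X):0\le t\le\varepsilon,\ X\in B_{\theta_t}\}\to[0,\varepsilon]\times\mathcal T(S),\qquad (t,X)\mapsto(t,\mathrm{gr}_{\theta_t}X)$$

is a proper local homeomorphism. Its fibres therefore have constant cardinality, which is 1 by Step 1. Hence B_θ has exactly one component. This proves Theorem 1 when ν is a multicurve.

### Step 3: general ν

Choose multicurves ν_k → ν disjoint from G. The diffeomorphisms f_k = gr_{θ+ν_k} converge locally uniformly on B_θ to f = gr_λ. By Proposition 12, f is proper.

The map f is real-analytic, by McMullen's normal family argument [M], which we recall. The grafted holonomy of a generator of π₁Σ along θ+ν_k is its original holonomy times a product of rotations. The axes are the lifted leaves crossing a fixed segment. They lie in a compact set of geodesics and have bounded total weight. Their endpoints move holomorphically over the quasi-Fuchsian space of Σ. So the holonomies extend to a locally bounded sequence of holomorphic maps on that space. By Montel's theorem the limiting holonomy is real-analytic in X, and by (F3) so is f.

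To prove injectivity we follow [DS]. A nonempty fibre K = f⁻¹(Y) is a compact real-analytic set. By triangulability of analytic sets [Ł], it is a retract of a relatively compact open neighbourhood U. Choose a closed ball D about Y that misses f(∂U).

For large k, the ball f_k⁻¹(D) contains K and misses ∂U, so it lies in U. Thus K is a retract of a ball, and is contractible. But a compact real-analytic set of dimension d has H_d(K;ℤ/2) ≠ 0 [BH]. So K is a point.

Hence f is a proper continuous injection between connected manifolds of the same dimension. By invariance of domain it is a homeomorphism. ∎

### Proof of Corollary 2

A cell decomposition satisfies (A3). So part 1 is Theorem 1 with ν = 0, under the correspondence in §2.

For part 2, add to a packing the dual circle of each interstice. This identifies packings of nerve τ with Delaunay patterns on the medial graph G of τ having all angles π/2 [SY, §2]. The graph G is 4-valent, so (A1) holds.

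The dual graph of $\tilde G$ is the vertex–face incidence graph of $\tilde\tau$. It is bipartite and has no double edges. Since $\tilde\tau$ is simple, two triangles that share two vertices also share the edge between them. So every 4-cycle of the dual graph surrounds exactly one vertex of $\tilde G$. A curve enclosing two or more vertices must therefore cross at least six edges. This gives (A2), and part 1 applies. ∎
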